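\documentclass[letterpaper,11pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\mlin}{m_{\mathrm{lin}}}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}

\begin{document}
\title{On the Dimension of Almost Isometric Embeddings into $\ell_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
How many coordinates does it take to represent $n$ points of $\ell_1$, again in $\ell_1$, if every distance may change by a relative error $\eps$? Newman and Rabinovich showed that $O(n/\eps^2)$ coordinates suffice, while Andoni, Charikar, Neiman and Nguyen showed that $n^{1-O(1/\log(1/\eps))}$ may be necessary.

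We improve both bounds. We show that $O(n/\eps)$ coordinates always suffice, and that $\Omega(n/\eps)$ are necessary whenever $1/n\le\eps\le 1/(2\log_2 n)$. For linear maps the answer is $\Theta(n/\eps)$ in the whole range $1/n\le\eps\le1/2$. For arbitrary maps and larger $\eps$ we prove a lower bound of $n^{1-O(\eps\log(1/\eps))}$. The lower bounds adapt the sparsification argument that Indyk and Razenshteyn developed for RIP-$1$ matrices.
\end{abstract}

\section{Introduction}
\label{s:intro}

The cost of storing and processing a set of vectors grows with their dimension. A standard remedy is {\em dimension reduction}: the vectors are replaced by shorter ones with nearly the same pairwise distances. In the Euclidean norm, $n$ points can be mapped into $O(\eps^{-2}\log n)$ dimensions with relative error $\eps$~\cite{JL84}, and the optimal dimension is now known for all $n$ and $\eps$~\cite{LN17,AK17,J26}.

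This paper is about the same question in the $\ell_1$ norm. Let $X\subseteq\Rbb^d$ be finite. We call a map $f\colon X\to\Rbb^m$ an {\em $\eps$-embedding} if
\begin{equation}
\label{e:emb}
(1-\eps)\|x-y\|_1\le\|f(x)-f(y)\|_1\le\|x-y\|_1
\end{equation}
for all $x,y\in X$. Up to scaling, this means that $f$ has distortion at most $1/(1-\eps)$. Let $m(n,\eps)$ be the least $m$ such that every set of at most $n$ points, in any dimension $d$, has an $\eps$-embedding into $\Rbb^m$. Define $\mlin(n,\eps)$ in the same way, but with $f$ required to be the restriction of a linear map. Clearly $m(n,\eps)\le\mlin(n,\eps)$. The problem of determining $m(n,\eps)$ appears, for instance, as Open Problem~5 in Linial's survey~\cite{L02}; see also~\cite{N18}.

The isometric case is understood: Ball~\cite{B90} proved that $m(n,0)=\Theta(n^2)$. For $\eps>0$, the results of Schechtman~\cite{S87} and Talagrand~\cite{T90} give $O(\eps^{-2}n\log n)$ dimensions. Using the sparsifiers of~\cite{BSS12}, Newman and Rabinovich~\cite{NR10} improved this to
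\begin{equation}
\label{e:nr}
m(n,\eps)=O(n/\eps^2).
\end{equation}
Recently Reis and Rothvoss~\cite{RR26} obtained a bound linear in $n$ even for embedding a whole $n$-dimensional subspace. For subspaces the factor $1/\eps^2$ is necessary, up to logarithms~\cite{LWW21}.

On the other side, Charikar and Sahai~\cite{CS02} proved that $\mlin(n,\eps)=\Omega(n)$ for constant distortion (see also~\cite{LMN05}). Brinkman and Charikar~\cite{BC05} showed that arbitrary maps with distortion $D$ need $n^{\Omega(1/D^2)}$ dimensions (see also~\cite{LN04}). Their exponent tends to $1/2$ as $D\to1$. Andoni, Charikar, Neiman and Nguyen~\cite{ACNN11} raised the bound for small $\eps$ to
\begin{equation}
\label{e:acnn}
m(n,\eps)\ge n^{1-O(1/\log(1/\eps))},
\end{equation}
and Regev~\cite{R13} gave an entropy proof of both results. The bound~\eqref{e:acnn} never exceeds $n$. It thus remained open how the dimension grows from about $n$ to $n^2$ as $\eps$ decreases, and whether~\eqref{e:nr} has the right dependence on $\eps$.

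\paragraph{Our results} We answer both questions. All logarithms are binary, $H$ is the binary entropy function, and all implied constants are absolute.

\begin{enumerate}
\item For every $n\ge2$ and every $0<\eps\le1/(2\log n)$,
\begin{equation}
\label{e:main}
m(n,\eps)=\Theta\left(\min\set{n/\eps,\;n^2}\right)
\end{equation}
(Theorem~\ref{t:lower} and Corollary~\ref{c:upper}). The upper bound holds for all $0<\eps<1$, and so improves~\eqref{e:nr} by a factor of $1/\eps$. The embedding selects some of the original coordinates and rescales them. The same upper bound holds in $\ell_p$ for $1\le p\le2$.

\item For linear maps, $\mlin(n,\eps)=\Theta(\min\{n/\eps,n^2\})$ for {\em all} $0<\eps\le1/2$ (Theorem~\ref{t:linear} and Corollary~\ref{c:upper}).

\item For all $0<\eps<1/2$ we have $m(n,\eps)\ge n^{1-H(\eps)}/16$ (Theorem~\ref{t:exponent}). This replaces the loss $O(1/\log(1/\eps))$ in the exponent of~\eqref{e:acnn} by $O(\eps\log(1/\eps))$. For example, at $\eps=0.01$ our exponent exceeds $0.91$, whereas the explicit bound of~\cite{R13} gives about $0.67$. We also show that $m(n,\eps)=\Omega(n^{1-H(2\eps)}/\eps)$ for $1/n\le\eps\le1/16$ (Theorem~\ref{t:lower}). Hence $m(n,\eps)=n^{1-o(1)}/\eps$ whenever $1/n\le\eps=o(1)$.
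\end{enumerate}

For non-linear maps and $\eps\gg1/\log n$, our upper and lower bounds differ by a factor of $n^{O(\eps\log(1/\eps))}$. In particular, we do not determine the exponent of $n$ for a fixed $\eps$. Note that $\ell_1$ is exceptional in that regime: in $\ell_p$, for fixed $1<p<\infty$ and fixed $\eps$, dimension $n^{o(1)}$ was recently shown to suffice~\cite{O26}.

\paragraph{Our techniques} The lower bounds follow a plan that Indyk and Razenshteyn~\cite{IR13} used for matrices with the Restricted Isometry Property in $\ell_1$ (RIP-$1$). They showed that such a matrix is a {\em generalized expander}: on any set $S$ of columns where it is almost isometric, $\sum_i\max_{j\in S}|a_{ij}|$ is close to $|S|$. One can therefore erase all but one entry of each row inside $S$ and lose little $\ell_1$ mass. If there are few rows, the resulting columns are very sparse, and a separate argument shows that they cannot be.

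We apply this plan to the matrix whose columns are the increments of $f$ along a path with $N$ steps. Since $f$ is not linear, this matrix need not be RIP-$1$. However, a single extra point forces it to nearly preserve the norm of a given Haar vector, and the Haar vectors turn out to be enough for sparsification. The path and the extra points form a small part of the diamond graph used in~\cite{BC05}, and our sparsification is a combinatorial form of the entropy argument of~\cite{R13}. The gain over~\eqref{e:acnn} comes from recursing on only one side of each diamond, which takes $2N$ points in place of about $N^2$.

To rule out sparse columns we attach $2k$ further points to every step, where $k\approx1/\eps$. They form a robust bipartite version of Ball's example~\cite{B90}, and they force the corresponding column to be spread over $\Omega(k^2)$ coordinates. Altogether, $O(kN)$ points need $\Omega(k^2N)$ dimensions.

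For the upper bound we repeatedly discard a constant fraction of the coordinates by partial coloring, as Reis and Rothvoss~\cite{RR20} did for graph sparsifiers. For graphs it is known that $1/\eps^2$ can be reduced to $1/\eps$, at the price of logarithmic factors, when only polynomially many values of the quadratic form have to be preserved~\cite{ACK16,CGP18,LWZ25}. We obtain such a saving for arbitrary point sets and with no logarithms. To do so we put weights on the edges of a Thorup--Zwick emulator~\cite{TZ06}. This reduces all $\binom n2$ distance constraints to the balancing of vectors of small Euclidean norm, for which partial coloring loses only a constant factor~\cite{S85,LM15}.

\section{Definitions}
\label{s:def}

We first fix some notation and describe the hard point sets.

The {\em mass} of a matrix $A$ is $\mass(A)=\sum_{i,j}|a_{ij}|$. For vectors, $u\wedge v$ is the coordinatewise minimum and $u_+$ is the coordinatewise positive part. If $u$ and $v$ are non-negative, then
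\begin{equation}
\label{e:min}
\|u\wedge v\|_1=\tfrac12\left(\|u\|_1+\|v\|_1-\|u-v\|_1\right).
\end{equation}

\begin{definition}[Splitting]
The \emph{splitting} of $x\in\Rbb^m$ is the non-negative vector $\tilde x=(x_+,(-x)_+)\in\Rbb^{2m}$.
\end{definition}

We have $\|\tilde x\|_1=\|x\|_1$ and $\|\tilde x-\tilde y\|_1=\|x-y\|_1$. The linear map $(u,v)\mapsto u-v$ takes $\tilde x$ back to $x$ and does not increase $\ell_1$-norms.

From now on $N=2^L$, where $L\ge1$ is an integer, and $k\ge1$ is an integer.

\begin{definition}[Dyadic interval]
The \emph{dyadic intervals} are the sets obtained from $[N]$ by repeated halving, including $[N]$ itself. Let $\Dc$ be the family of the $N-1$ dyadic intervals of size at least $2$. The left and right halves of $I\in\Dc$ are denoted by $I^-$ and $I^+$.
\end{definition}

Every $j\in[N]$ lies in exactly $L$ members of $\Dc$.

\begin{definition}[Hard sets]
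In the space $\Rbb^{[N]\times[k]\times[k]}$, let $b_j$, $r_{j,s}$ and $c_{j,s}$ be the indicator vectors of $\{j\}\times[k]\times[k]$, $\{j\}\times\{s\}\times[k]$ and $\{j\}\times[k]\times\{s\}$, respectively. The set $X_{N,k}$ consists of
\begin{itemize}
\item the points $p_0=0$ and $p_j=b_1+\ldots+b_j$ for $j\in[N]$;
\item the point $w_I=p_\alpha+p_\gamma-p_{(\alpha+\gamma)/2}$ for every $I=\{\alpha+1,\ldots,\gamma\}\in\Dc$;
\item the points $p_{j-1}+r_{j,s}$ and $p_{j-1}+c_{j,s}$ for $j\in[N]$ and $s\in[k]$.
\end{itemize}
The set $Y_{N,k}$ consists of $X_{N,k}$ and the $N$ points $\sum_jh_jb_j$, where $h\in\{-1,1\}^N$ ranges over the rows of a fixed $N\times N$ Hadamard matrix.
\end{definition}

Thus $|X_{N,k}|\le|Y_{N,k}|\le(2k+3)N\le5kN$. For $k=1$ the third item adds no new points, so $|X_{N,1}|\le2N$.

\begin{definition}[Increment matrix]
Let $f\colon X_{N,k}\to\Rbb^m$ be an $\eps$-embedding. Its \emph{increment matrix} is the $m\times N$ matrix $A$ with columns
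$$
a_j=\frac{f(p_j)-f(p_{j-1})}{k^2}.
$$
\end{definition}

Since $\|b_j\|_1=k^2$, we have $1-\eps\le\|a_j\|_1\le1$. In particular $\mass(A)\ge(1-\eps)N$, and every entry of $A$ has absolute value at most $1$.

\section{Sparsification of increment matrices}
\label{s:sparse}

The goal of this section is to show that a constant fraction of the mass of an increment matrix is carried by a few entries in each row. We treat arbitrary embeddings first (Theorem~\ref{t:sparse}) and linear ones afterwards (Theorem~\ref{t:sparse_linear}).

\begin{theorem}
\label{t:sparse}
Let $0<\eps\le1/2$, and let $A$ be the increment matrix of an $\eps$-embedding of $X_{N,k}$. Then the non-zero entries of $A$ can be given labels $\lambda_{ij}\in\{0,1,\ldots,L\}$ so that
\begin{itemize}
\item for every $t$, each row has at most $2\binom Lt$ entries with label $t$;
\item $\sum|a_{ij}|\lambda_{ij}\le\eps L\cdot\mass(A)$, where the sum is over the non-zero entries.
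\end{itemize}
\end{theorem}

The proof takes two lemmas. The first is our substitute for the RIP-$1$ property.

\begin{lemma}
\label{l:haar}
For every $I\in\Dc$,
$$
\Bigl\|\sum_{j\in I^-}a_j-\sum_{j\in I^+}a_j\Bigr\|_1\ge(1-2\eps)|I|.
$$
\end{lemma}
\begin{proof}
Let $I=\{\alpha+1,\ldots,\gamma\}$ and $\beta=(\alpha+\gamma)/2$. The two sums telescope, so $k^2$ times the vector in question equals
$$
2f(p_\beta)-f(p_\alpha)-f(p_\gamma)
=2\bigl(f(p_\beta)-f(w_I)\bigr)+\bigl(f(w_I)-f(p_\alpha)\bigr)+\bigl(f(w_I)-f(p_\gamma)\bigr).
$$
We have $\|p_\beta-w_I\|_1=k^2|I|$ and $\|w_I-p_\alpha\|_1=\|w_I-p_\gamma\|_1=k^2|I|/2$. By~\eqref{e:emb} and the triangle inequality, the right-hand side has norm at least $2(1-\eps)k^2|I|-k^2|I|$.
\end{proof}

For a dyadic interval $I$ put $\mu_I=\sum_{j\in I}\tilde a_j\in\Rbb^{2m}$. The second lemma is an expansion property: the two halves of an interval put their mass on nearly disjoint sets of coordinates.

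\begin{lemma}
\label{l:overlap}
For every $I\in\Dc$ we have $\|\mu_{I^-}\wedge\mu_{I^+}\|_1\le\eps\|\mu_I\|_1$.
\end{lemma}
\begin{proof}
The map $(u,v)\mapsto u-v$ takes $\mu_{I^-}-\mu_{I^+}$ to the vector of Lemma~\ref{l:haar}. Since $\|\mu_I\|_1\le|I|$ and $\eps\le1/2$, it follows that
$$
\|\mu_{I^-}-\mu_{I^+}\|_1\ge(1-2\eps)|I|\ge(1-2\eps)\|\mu_I\|_1.
$$
Now apply~\eqref{e:min}, using $\|\mu_{I^-}\|_1+\|\mu_{I^+}\|_1=\|\mu_I\|_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sparse}]
Let $\tilde A$ be the $2m\times N$ matrix with columns $\tilde a_j$, and fix a row $i\in[2m]$. For each $I\in\Dc$, call a half $J$ of $I$ {\em light} if it has the smaller value of $(\mu_J)_i$. In case of a tie only the left half is light. Let $\tilde\lambda_{ij}$ be the number of light intervals that contain $j$.

An index $j\in[N]$ corresponds to a sequence of $L$ choices, each between a light half and the other half. Hence exactly $\binom Lt$ indices $j$ have $\tilde\lambda_{ij}=t$. Moreover, $\sum_j\tilde a_{ij}\tilde\lambda_{ij}$ is the sum of $(\mu_J)_i$ over all light $J$. Summing over $i$ and using Lemma~\ref{l:overlap}, we get
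$$
\sum_{i,j}\tilde a_{ij}\tilde\lambda_{ij}=\sum_{I\in\Dc}\|\mu_{I^-}\wedge\mu_{I^+}\|_1\le\eps\sum_{I\in\Dc}\|\mu_I\|_1=\eps L\cdot\mass(A).
$$
If $a_{ij}\ne0$, then one of $\tilde a_{ij}$ and $\tilde a_{m+i,j}$ equals $|a_{ij}|$ and the other is zero. Give $a_{ij}$ the label of the non-zero one. Both claims follow.
\end{proof}

By Markov's inequality, the entries with labels greater than $2\eps L$ carry at most half of the mass. Erasing them gives the following.

\begin{corollary}
\label{c:sparse}
In the setting of Theorem~\ref{t:sparse}, one can set some entries of $A$ to zero so that the resulting matrix has mass at least $N/4$ and at most $2\sum_{0\le t\le2\eps L}\binom Lt$ non-zero entries per row.
\end{corollary}

For linear maps the random-sign argument of~\cite{IR13} applies directly, because it needs only pairwise independent signs. Hadamard vectors were used for the same purpose in~\cite{CS02,LMN05}.

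\begin{theorem}
\label{t:sparse_linear}
Let $0<\eps\le1/2$, and let $A$ be the increment matrix of a linear $\eps$-embedding of $Y_{N,k}$. Then one can set some entries of $A$ to zero so that the resulting matrix has mass at least $N/4$ and at most one non-zero entry per row.
\end{theorem}
\begin{proof}
Let $h$ be a uniformly random row of the Hadamard matrix. By linearity, $k^2Ah=f(\sum_jh_jb_j)-f(0)$, so $\|Ah\|_1\ge(1-\eps)N$. Since $\mathrm E[h_jh_{j'}]=0$ for $j\ne j'$, two applications of the Cauchy--Schwarz inequality give
\begin{align*}
(1-\eps)N\le\mathrm E\|Ah\|_1\le\sum_i\Bigl(\sum_ja_{ij}^2\Bigr)^{1/2}
&\le\sum_i\Bigl(\max_j|a_{ij}|\Bigr)^{1/2}\Bigl(\sum_j|a_{ij}|\Bigr)^{1/2}\\
&\le\Bigl(\sum_i\max_j|a_{ij}|\Bigr)^{1/2}N^{1/2}.
\end{align*}
Thus $\sum_i\max_j|a_{ij}|\ge(1-\eps)^2N\ge N/4$. Keep one entry of largest absolute value in each row.
\end{proof}

\section{Lower bounds for almost isometric embeddings}
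\label{s:lower}

We now turn sparse rows into lower bounds on the dimension. The dependence on $\eps$ comes from the following general statement.

\begin{theorem}
\label{t:general}
Let $A$ be the increment matrix of an $\eps$-embedding $f\colon X_{N,k}\to\Rbb^m$, where $\eps k\le1/16$. Suppose that setting some entries of $A$ to zero gives a matrix with mass at least $N/4$ and at most $\Delta$ non-zero entries per row. Then
$$
m\ge\frac{k^2N}{16\Delta}.
$$
\end{theorem}

The reason is that most of the mass of each column lies in entries of size $O(1/k^2)$.

\begin{lemma}
\label{l:flat}
For every $j\in[N]$,
$$
\sum_{i\in[m]}\left(|a_{ij}|-\frac{1+\eps k}{k^2}\right)_+\le2\eps k.
$$
\end{lemma}
\begin{proof}
Translate $f$ so that $f(p_{j-1})=0$. Let $v$, $x_s$ and $y_s$ be the splittings of $f(p_j)$, $f(p_{j-1}+r_{j,s})$ and $f(p_{j-1}+c_{j,s})$. Then $v=k^2\tilde a_j$. In the original space,
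$$
\|b_j\|_1=k^2,\qquad\|r_{j,s}\|_1=k,\qquad\|b_j-r_{j,s}\|_1=k^2-k,\qquad\|r_{j,s}-c_{j,t}\|_1=2k-2,
$$
and $\|r_{j,s}-r_{j,t}\|_1=2k$ for $s\ne t$. The same holds with $r$ and $c$ exchanged. Hence~\eqref{e:emb} and~\eqref{e:min} give
\begin{align}
\|x_s\wedge v\|_1&\ge\tfrac12\bigl((1-\eps)(k+k^2)-(k^2-k)\bigr)=k-\tfrac12\eps k(k+1),\label{e:xv}\\
\|x_s\wedge x_t\|_1&\le\tfrac12\bigl(2k-(1-\eps)2k\bigr)=\eps k\qquad(s\ne t),\label{e:xx}\\
\|x_s\wedge y_t\|_1&\le\tfrac12\bigl(2k-(1-\eps)(2k-2)\bigr)\le1+\eps k.\label{e:xy}
\end{align}

Let $x$ be the coordinatewise maximum of $x_1,\ldots,x_k$, and define $y$ similarly. Any non-negative reals $z_1,\ldots,z_k$ satisfy $\max_sz_s\ge\sum_sz_s-\sum_{s<t}\min\{z_s,z_t\}$. Apply this to each coordinate of the vectors $x_s\wedge v$. By~\eqref{e:xv} and~\eqref{e:xx},
$$
\|x\wedge v\|_1\ge k\left(k-\tfrac12\eps k(k+1)\right)-\binom k2\eps k=k^2-\eps k^3.
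$$
Therefore $\|(v-x)_+\|_1=\|v\|_1-\|x\wedge v\|_1\le\eps k^3$. By symmetry, $\|(v-y)_+\|_1\le\eps k^3$.

Each coordinate of $x\wedge y$ is a coordinate of some $x_s\wedge y_t$, so by~\eqref{e:xy} it is at most $1+\eps k$. Since $v\le(x\wedge y)+(v-x)_++(v-y)_+$ coordinatewise, we obtain
$$
\sum_{i\in[2m]}\bigl(v_i-(1+\eps k)\bigr)_+\le2\eps k^3.
$$
The non-zero coordinates of $v$ are exactly the non-zero numbers $k^2|a_{ij}|$. Dividing by $k^2$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:general}]
At most $m\Delta$ non-zero entries remain. Bounding their mass by Lemma~\ref{l:flat},
$$
\frac N4\le m\Delta\cdot\frac{1+\eps k}{k^2}+2\eps kN\le\frac{2m\Delta}{k^2}+\frac N8.
$$
Rearranging gives the claim.
\end{proof}

It remains to choose the parameters. Given $1/n\le\eps\le1/16$, let $k=\lfloor1/(16\eps)\rfloor$. Then $1/32\le\eps k\le1/16$ and $10k\le n$. Let $N$ be the largest power of two with $5kN\le n$. Then $2\le N<n$ and $N>n/(10k)$, so
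\begin{equation}
\label{e:param}
|X_{N,k}|\le|Y_{N,k}|\le n\qquad\text{and}\qquad k^2N\ge\frac{kn}{10}\ge\frac n{320\,\eps}.
\end{equation}

\begin{theorem}
\label{t:lower}
If $1/n\le\eps\le1/16$, then $m(n,\eps)=\Omega(n^{1-H(2\eps)}/\eps)$. If $n\ge2$ and $0<\eps\le1/(2\log n)$, then $m(n,\eps)=\Omega(\min\{n/\eps,n^2\})$.
\end{theorem}
\begin{proof}
Let $1/n\le\eps\le1/16$. Corollary~\ref{c:sparse}, Theorem~\ref{t:general} and~\eqref{e:param} give
$$
m(n,\eps)=\Omega\left(\frac n{\eps V}\right),\qquad\text{where }V=\sum_{0\le t\le2\eps L}\binom Lt.
$$
The first claim follows from the standard estimate $V\le2^{H(2\eps)L}\le n^{H(2\eps)}$.

For the second claim we may assume $n\ge256$, since $m(n,\eps)\ge1$. Then $1/n\le1/(2\log n)\le1/16$. If $1/n\le\eps\le1/(2\log n)$, then $2\eps L<1$ because $L<\log n$, and so $V=1$. If $\eps<1/n$, then $m(n,\eps)\ge m(n,1/n)=\Omega(n^2)$.
\end{proof}

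\begin{theorem}
\label{t:linear}
If $n\ge2$ and $0<\eps\le1/2$, then $\mlin(n,\eps)=\Omega(\min\{n/\eps,n^2\})$.
\end{theorem}
\begin{proof}
As before, we may assume that $n\ge16$ and $\eps\ge1/n$. If $\eps\le1/16$, combine Theorem~\ref{t:sparse_linear}, Theorem~\ref{t:general} with $\Delta=1$, and~\eqref{e:param}. If $\eps>1/16$, take $Y_{N,1}$ with $n/10<N\le n/5$. The matrix given by Theorem~\ref{t:sparse_linear} has at most $m$ non-zero entries, each of absolute value at most $1$. Hence $m\ge N/4=\Omega(n/\eps)$.
\end{proof}

For constant $\eps$ we get a better exponent by using the labels themselves.

\begin{theorem}
\label{t:exponent}
If $n\ge2$ and $0<\eps<1/2$, then $m(n,\eps)\ge n^{1-H(\eps)}/16$.
\end{theorem}
\begin{proof}
We may assume $n\ge4$. Take $X_{N,1}$ with $n/4<N\le n/2$, an $\eps$-embedding of it into $\Rbb^m$, and the labels of Theorem~\ref{t:sparse}. Let $\xi=\eps/(1-\eps)<1$. The function $t\mapsto\xi^t$ is convex and decreasing. By Jensen's inequality, and since $|a_{ij}|\le1$,
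$$
\mass(A)\cdot\xi^{\eps L}\le\sum_{a_{ij}\ne0}|a_{ij}|\,\xi^{\lambda_{ij}}\le2m\sum_{t=0}^L\binom Lt\xi^t=2m(1+\xi)^L.
$$
We have $\mass(A)\ge N/2$ and $\xi^\eps/(1+\xi)=\eps^\eps(1-\eps)^{1-\eps}=2^{-H(\eps)}$. Therefore $m\ge N^{1-H(\eps)}/4\ge n^{1-H(\eps)}/16$.
\end{proof}

\section{Upper bounds for almost isometric embeddings}
\label{s:upper}

We now show that $O(n/\eps)$ coordinates are enough. It is convenient to prove this for sums of squared Hilbert distances.

\begin{theorem}
\label{t:upper}
Let $X$ be a set of at most $n$ points, let $\phi_1,\ldots,\phi_d$ be maps from $X$ to a real Hilbert space, and let
$$
\rho(x,y)^2=\sum_{i\in[d]}\|\phi_i(x)-\phi_i(y)\|^2.
$$
For every $0<\eps<1$ there are weights $\omega_1,\ldots,\omega_d\ge0$, of which $O(n/\eps)$ are non-zero, such that for all $x,y\in X$
$$
(1-\eps)\rho(x,y)^2\le\sum_{i\in[d]}\omega_i\|\phi_i(x)-\phi_i(y)\|^2\le\rho(x,y)^2.
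$$
\end{theorem}

We need two tools. The first is the partial coloring theorem of Lovett and Meka, with the origin as the starting point.

\begin{theorem}[\cite{LM15}]
\label{t:lm}
Let $v_1,\ldots,v_r\in\Rbb^q$, and let $\kappa_1,\ldots,\kappa_r\ge0$ satisfy $\sum_t\exp(-\kappa_t^2/16)\le q/16$. Then for every $\delta>0$ there is $z\in[-1,1]^q$ such that $|\langle z,v_t\rangle|\le\kappa_t\|v_t\|_2$ for all $t$, and $|z_i|\ge1-\delta$ for at least $q/2$ indices $i$.
\end{theorem}

The second tool plays the role of a spanner with $O(n)$ edges and constant stretch. Such spanners do not exist in general, but the following weighted relaxation does. For an edge $e$, we write $\rho(e)$ for the distance between its endpoints.

\begin{lemma}
\label{l:emulator}
Let $(X,\rho)$ be a metric space with at most $n$ points, and let $C_0=2304$. There is a loopless multigraph $(X,E)$ with edge weights $\theta_e>0$ such that
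\begin{itemize}
\item $\sum_{e\in E}\theta_e^2\le C_0n$;
\item any $x,y\in X$ are joined by a walk $e_1,\ldots,e_r$ with $\sum_t\rho(e_t)/\theta_{e_t}\le\rho(x,y)$.
\end{itemize}
\end{lemma}

The graph is the emulator of~\cite{TZ06}, and we prove the lemma in Appendix~\ref{s:emulator}. Together, the two tools let us remove a constant fraction of the terms at a relative error of $O(n/d)$.

\begin{lemma}
\label{l:step}
Let $C_1=32C_0+1$. In the setting of Theorem~\ref{t:upper} there are weights $\omega_1,\ldots,\omega_d\ge0$, of which at most $7d/8$ are non-zero, such that for all $x,y\in X$
$$
\Bigl|\sum_{i\in[d]}\omega_i\|\phi_i(x)-\phi_i(y)\|^2-\rho(x,y)^2\Bigr|\le\frac{C_1n}d\,\rho(x,y)^2.
$$
\end{lemma}
\begin{proof}
The function $\rho$ is a distance in a direct sum of Hilbert spaces, so it satisfies the triangle inequality. If $\rho(x,y)=0$, then $\phi_i(x)=\phi_i(y)$ for all $i$, and we identify $x$ with $y$. Thus we may assume that $\rho$ is a metric. Take the graph of Lemma~\ref{l:emulator}, and name the endpoints of each edge $e^-$ and $e^+$. Define
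$$
u_{i,e}=\frac{\theta_e}{\rho(e)}\bigl(\phi_i(e^+)-\phi_i(e^-)\bigr),\qquad
G_i=\bigl(\langle u_{i,e},u_{i,e'}\rangle\bigr)_{e,e'\in E}.
$$
Each $G_i$ is positive semidefinite, so its Frobenius norm is at most its trace. Hence
$$
\sum_i\|G_i\|_F\le\sum_i\tr G_i=\sum_{e\in E}\frac{\theta_e^2}{\rho(e)^2}\sum_i\|\phi_i(e^+)-\phi_i(e^-)\|^2=\sum_{e\in E}\theta_e^2\le C_0n.
$$
Let $\sigma=2C_0n/d$ and $S=\{i\in[d]:\|G_i\|_F\le\sigma\}$. By Markov's inequality, $|S|\ge d/2$.

For $e,e'\in E$ let $v_{ee'}=(G_i(e,e'))_{i\in S}\in\Rbb^S$. Then $\sum_{e,e'}\|v_{ee'}\|_2^2\le|S|\sigma^2$. Discard the zero vectors, and for the others put $\kappa_{ee'}=16\sigma/\|v_{ee'}\|_2$. Since $\exp(-t)\le1/t$ for $t>0$,
$$
\sum_{e,e'}\exp(-\kappa_{ee'}^2/16)\le\sum_{e,e'}\frac{\|v_{ee'}\|_2^2}{16\sigma^2}\le\frac{|S|}{16}.
$$
Apply Theorem~\ref{t:lm} with $\delta=n/d$, and set $z_i=0$ for $i\notin S$. We get $z\in[-1,1]^d$ such that every entry of $G=\sum_iz_iG_i$ has absolute value at most $16\sigma$, and $|z_i|\ge1-\delta$ for at least $d/4$ indices. Replacing $z$ by $-z$ if necessary, we may assume that $1+z_i\le\delta$ for at least $d/8$ indices.

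Fix $x,y\in X$ and sum the increments of $\phi_i$ along the walk from Lemma~\ref{l:emulator}. This gives a vector $\alpha\in\Rbb^E$, {\em the same for all $i$}, with
$$
\phi_i(x)-\phi_i(y)=\sum_{e\in E}\alpha_eu_{i,e}\qquad\text{and}\qquad\|\alpha\|_1\le\rho(x,y).
$$
Consequently,
$$
\Bigl|\sum_iz_i\|\phi_i(x)-\phi_i(y)\|^2\Bigr|=|\alpha^TG\alpha|\le16\sigma\|\alpha\|_1^2\le16\sigma\rho(x,y)^2.
$$
Let $\omega_i=0$ if $1+z_i\le\delta$, and $\omega_i=1+z_i$ otherwise. This rounding changes the weighted sum by at most $\delta\rho(x,y)^2$. The total relative error is thus at most $16\sigma+\delta=C_1n/d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:upper}]
As long as more than $16C_1n/\eps$ maps remain, apply Lemma~\ref{l:step} to the current maps, replace each $\phi_i$ by $\sqrt{\omega_i}\,\phi_i$, and delete the maps of weight zero. Let $d_t$ be the number of maps before step $t$, and let $\eta_t=C_1n/d_t$. The last $\eta_t$ is less than $\eps/16$, and $\eta_t\le\frac78\eta_{t+1}$. Hence $\sum_t\eta_t\le\eps/2$.

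Over the whole process each squared distance is multiplied by a factor between $\prod_t(1-\eta_t)$ and $\prod_t(1+\eta_t)$. Divide the accumulated weights by the latter product. The factor is then at most $1$ and at least
$$
\prod_t\frac{1-\eta_t}{1+\eta_t}\ge\prod_t(1-2\eta_t)\ge1-\eps,
$$
and at most $16C_1n/\eps$ weights are non-zero.
\end{proof}

Specializing to coordinates completes the proof of~\eqref{e:main} and of its linear counterpart.

\begin{corollary}
\label{c:upper}
Let $1\le p\le2$ and $0<\eps<1$, and let $X\subseteq\Rbb^d$ have at most $n$ points. There is a linear map $f\colon\Rbb^d\to\Rbb^m$ with $m=O(\min\{n/\eps,n^2\})$ such that for all $x,y\in X$
$$
(1-\eps)\|x-y\|_p\le\|f(x)-f(y)\|_p\le\|x-y\|_p.
$$
In particular, $m(n,\eps)\le\mlin(n,\eps)=O(\min\{n/\eps,n^2\})$.
\end{corollary}
\begin{proof}
There is a map $\psi$ from $\Rbb$ to a Hilbert space with $\|\psi(s)-\psi(t)\|^2=|s-t|^p$ for all $s,t$. For $p=1$, let $\psi(t)\in L_2(\Rbb)$ be the indicator of the segment between $0$ and $t$. For $1<p\le2$ this is a theorem of Schoenberg~\cite{S38}. Apply Theorem~\ref{t:upper} to $\phi_i(x)=\psi(x_i)$, and let
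$$
f(x)=\bigl(\omega_i^{1/p}x_i\bigr)_{i:\,\omega_i>0}.
$$
This map has $O(n/\eps)$ coordinates, and it satisfies the required inequalities because $(1-\eps)^{1/p}\ge1-\eps$.

The bound $n^2$ is the classical one~\cite{B90}. The vector of all $\|x-y\|_p^p$, indexed by the pairs of points, lies in the cone generated by the $d$ vectors $(|x_i-y_i|^p)_{\{x,y\}}$. By Carath\'eodory's theorem it is a non-negative combination of at most $\binom n2$ of them. Using the coefficients as the weights $\omega_i$ makes $f$ an isometry on $X$.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{l:emulator}}
\label{s:emulator}

We use the random hierarchy of Thorup and Zwick~\cite{TZ06}. The stretch grows by a factor of $3$ from one level to the next. The number of edges decreases much faster, so we can afford large weights on the high levels.

Let $q=1/72$ and $X_0=X$. Obtain $X_{j+1}$ from $X_j$ by keeping each point independently with probability $q$. With probability $1$, the set $X_j$ is empty for all large $j$.

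For $x\in X_j$, list the points of $X_j$ by non-decreasing distance from $x$, breaking ties by a fixed order on $X$. The list starts with $x$ itself. If $X_{j+1}\ne\emptyset$, let $\pi_j(x)$ be the first point of the list that belongs to $X_{j+1}$, and join $x$ to every other point of the list up to and including $\pi_j(x)$. If $X_{j+1}=\emptyset$, join $x$ to all other points of the list. We say that these edges have {\em level} $j$, and give each of them the weight $\theta_e=4\cdot6^j$.

We first bound the weights. Condition on $X_j$. The $t$-th point in the list of $x$ is reached only if none of the previous $t-1$ points is kept, which has probability $(1-q)^{t-1}$. So $x$ creates at most $1/q$ edges of level $j$ in expectation. Since $\mathrm E|X_j|\le q^jn$,
$$
\mathrm E\sum_{e\in E}\theta_e^2\le\sum_{j\ge0}16\cdot36^j\cdot q^{j-1}n=16\cdot72\,n\sum_{j\ge0}2^{-j}=2304\,n.
$$
Fix an outcome with finitely many levels for which $\sum_e\theta_e^2\le2304\,n$.

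Now we construct the walk between $x$ and $y$. Put $x_0=x$ and $y_0=y$, and suppose that $x_j,y_j\in X_j$ have been defined. If $x_j=y_j$, stop. If an edge of level $j$ joins them, use this edge and stop. Otherwise $X_{j+1}\ne\emptyset$, the point $y_j$ comes after $\pi_j(x_j)$ in the list of $x_j$, and $x_j$ comes after $\pi_j(y_j)$ in the list of $y_j$. Put $x_{j+1}=\pi_j(x_j)$ and $y_{j+1}=\pi_j(y_j)$. Each of these two moves either stays in place or uses an edge of level $j$ and length at most $\rho(x_j,y_j)$. By the triangle inequality, $\rho(x_{j+1},y_{j+1})\le3\rho(x_j,y_j)$.

The process stops, since there are finitely many levels. The resulting walk $x_0,x_1,\ldots,y_1,y_0$ uses at most two edges of each level $j$, and each of them has length at most $\rho(x_j,y_j)\le3^j\rho(x,y)$. Therefore
$$
\sum_t\frac{\rho(e_t)}{\theta_{e_t}}\le\sum_{j\ge0}\frac{2\cdot3^j}{4\cdot6^j}\,\rho(x,y)=\rho(x,y),
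$$
which proves the lemma. \qed

\end{document}
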